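\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dd}{\partial}
\newcommand{\La}{\varLambda}
\newcommand{\Ga}{\varGamma}
\newcommand{\Si}{\varSigma}
\newcommand{\Om}{\varOmega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{The Legendrian conormal does not determine the knot group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
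Let $K\subset\R^n$ be a knotted sphere of codimension 2. The Legendrian isotopy class of its unit conormal $\La_K$ is known to determine the integral group ring of the knot group. We prove that it does not determine the group: for every $n\geq 12$ there are infinitely many knots with pairwise non-isomorphic groups whose unit conormals are all Legendrian isotopic. The isotopies are built from units of the group ring with trivial Whitehead torsion. We also prove that the projectivized conormal does determine the knot group, in every dimension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns how much of the fundamental group of a knot complement is visible to contact topology. We turn units of the group ring into Legendrian isotopies between conormals. We then use these isotopies to show that infinitely many knots with different groups can have the same Legendrian conormal.

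A \emph{knot} is a smooth submanifold $K$ of $S^n$ or $\R^n$ which is diffeomorphic to $S^{n-2}$. We write $M_K$ for its complement and $\La_K$ for its unit conormal, and we call $\pi_1(M_K)$ its \emph{group}. The unit cotangent fiber at a point $x$ is denoted by $\La_x$.

Let $K\subset S^n$ be obtained by spinning a knot in $S^{n-5}$, and let $\pi$ be its group. Fix a wedge of circles $\Ga\subset S^n$. Given a homomorphism $\alpha_*\colon\pi_1(\Ga)\to\pi$, we move $K$ to a knot $K_\alpha\subset S^n\setminus\Ga$ in whose complement $\Ga$ represents $\alpha_*$ (see Section~\ref{sec:knots} for details). A smooth isotopy in $S^n\setminus\Ga$ changes $\alpha_*$ only by an automorphism of $\pi$. Legendrian isotopies can do more. Call a unit of $\Z[\pi]$ \emph{simple} if its class in the Whitehead group $\Wh(\pi)$ vanishes.

\begin{thm}[Theorem~\ref{thm:isotopy}]\label{thm:A}
Let $n\geq12$. Let $A$ be a finitely generated group, and let $\phi,\phi'\colon A\to\pi$ be homomorphisms which are conjugate by a simple unit of $\Z[\pi]$. Suppose that $\alpha_*=\phi\circ\nu$ and $\alpha'_*=\phi'\circ\nu$ for some homomorphism $\nu\colon\pi_1(\Ga)\to[A,A]$. Then $\La_{K_\alpha}$ and $\La_{K_{\alpha'}}$ are Legendrian isotopic in $ST^*(S^n\setminus\Ga)$.
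\end{thm}

The proof goes as follows. We replace each point of $\Ga$ by a \emph{tube}, which is a half-space with a small trivial handle attached at that point. A tube does not remember the core of its handle. By the $s$-cobordism theorem we may exchange the core for a disk which represents the given unit, and this deforms the family of tubes along $\alpha$ into the family along $\alpha'$. An explicit formula converts tubes into Legendrian spheres which miss the conormal, although their fronts cross the knot. Finally, a rescaling argument lets us keep these spheres fixed and move the conormal.

\subsection{Applications}
The isotopy in Theorem~\ref{thm:A} takes place over $S^n\setminus\Ga$, so it persists when $S^n\setminus\Ga$ is re-embedded in $\R^n$. The group of the resulting satellite knot depends on $\alpha_*$. Starting from a unit discovered by Hertweck \cite{Her}, we obtain our main result.

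\begin{thm}[Theorem~\ref{thm:groups}]\label{thm:B}
For every $n\geq12$ there are knots $K_0,K_1,K_2,\ldots\subset\R^n$ such that the unit conormals $\La_{K_j}\subset ST^*\R^n$ are all Legendrian isotopic, and the groups $\pi_1(M_{K_j})$ are pairwise non-isomorphic.
\end{thm}

If we view these knots in $S^n=\R^n\cup\{x\}$, then the links $\La_{K_j}\cup\La_x$ of the kind studied in \cite{ENS,Asp} are all Legendrian isotopic. Hence no invariant of this link, whether it is defined by holomorphic curves, sheaves or generating functions, can recover the knot group in general.

The isotopies necessarily break the antipodal symmetry of the conormal. Write $P\La_K$ for the image of $\La_K$ in the projectivized cotangent bundle $PT^*\R^n$.

\begin{thm}[Theorem~\ref{thm:proj}]\label{thm:C}
Let $K,K'\subset\R^n$ be closed submanifolds of codimension at least $2$, with $n$ arbitrary. If $P\La_K$ and $P\La_{K'}$ are Legendrian isotopic in $PT^*\R^n$, then $\pi_1(M_K)\cong\pi_1(M_{K'})$.
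\end{thm}

So the Legendrians $P\La_{K_j}$ are pairwise non-isotopic, and they all become isotopic in the double cover. We make no claim about Theorem~\ref{thm:B} for $4\leq n\leq11$.

\subsection{Relation to other results}
Shende \cite{She} and Ekholm--Ng--Shende \cite{ENS} proved that the conormal torus determines a knot in $\R^3$ up to mirror image. Both proofs first recover $\Z[\pi_1(M_K)]$, and then recover $\pi_1(M_K)$ because classical knot groups are left-orderable. Shende's argument recovers the group ring in every dimension, and he points out that nontrivial units are the obstacle to passing from the ring to the group \cite[Section 2]{She}. Theorem~\ref{thm:B} shows that this obstacle cannot be overcome. Theorem~\ref{thm:C} is proved by combining his argument with duality.

In higher dimensions, Asplund \cite{Asp} identified the partially wrapped Floer cochains of a fiber with chains on the based loop space of $M_K$. He used this to distinguish certain knots with group $\Z$ from the unknot. Okamoto \cite{Oka} distinguished conormals in codimension at least 4, and records the general question of whether $\La_K$ determines $K$. We are not aware of earlier examples of knots in $\R^n$ with isotopic conormals and different groups.

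Several of our ingredients are borrowed. Tubes are due to Waldhausen \cite{Wal}. They have been used to study nearby Lagrangians and Legendrian torsion in \cite{ACGK,AIS,OAI}, and the relevance of pseudoisotopy theory to Legendrians goes back to Eliashberg--Gromov \cite{EG}. The spheres in Section~\ref{sub:pairs} are modeled on the boundaries of the Lagrangian disks which Abouzaid--Seidel \cite{AS} and Lazarev--Sylvan \cite{LS} associate to domains in a sphere. The idea of using conjugation by a unit to produce different groups with the same group ring is due to Mazur \cite{Maz}.

\subsection{Organization of the paper}
Section~\ref{sec:knots} defines the knots $K_\alpha$. Section~\ref{sec:tubes} deforms families of tubes and uses only differential topology. Section~\ref{sec:leg} contains the contact topology and the proof of Theorem~\ref{thm:A}. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Section~\ref{sec:app}.

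\section{Knots in the complement of a graph}\label{sec:knots}
In this section we fix notation and define the knots $K_\alpha$. We assume $n\geq12$ everywhere except in Section~\ref{sub:proj}, and we put $m=n-2$.

We regard a point of a unit cotangent bundle as the ray $[\zeta]$ spanned by a nonzero covector. Diffeomorphisms and open embeddings then lift to contact maps, which we denote by the same letters. Families of smooth objects are continuous in the $C^\infty$-topology, and any compact supports are locally uniform in the parameter. Families parametrized by manifolds are smoothed, and corners are rounded, without comment.

\subsection{Spun knots}
Take a knot in $S^{n-5}$ with group $\pi$. Removing a small ball centered on the knot leaves a disk pair $(D^{n-5},D^{n-7})$. Denote its interior by $(\R^{n-5},k)$ and let $X=\R^{n-5}\setminus k$, so that $\pi_1(X)=\pi$. The \emph{spun knot} is
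\[
(S^n,K)=\dd\big((D^{n-5},D^{n-7})\times D^6\big).
\]
By van Kampen's theorem the inclusion of a slice $X\subset M_K$ is an isomorphism on $\pi_1$. A chart $\R^5\subset\dd D^6$ gives a chart
\[
\R^m\times\R^2\subset S^n\quad\text{in which}\quad K=Z\times\R^2,\qquad Z=k\times\R^3\subset\R^m .
\]
We use coordinates $(z,y)\in\R^m\times\R^2$ and $z=(x,t,r)\in\R^{n-4}\times\R\times\R$. Note that $\dd_t$ is tangent to $Z$. We regard $X$ as a subset of $\R^{n-4}$ and of $\R^m$ by setting the remaining coordinates equal to zero.

\subsection{The knots $K_\alpha$}
Let $\Ga\subset\R^2$ be a wedge of $d$ circles with a compact regular neighborhood $T\subset\R^2$, and let $F=\pi_1(\Ga)=\pi_1(T)$. We identify $\Ga$ with $\{0\}\times\Ga\subset S^n$. Fix a function $\chi\colon\R^2\to[0,1]$ which equals $1$ on $\Ga$ and is supported in the interior of $T$. Fix also a smooth family $\{\tau_v\}_{v\in\R^m}$ of compactly supported diffeomorphisms of $\R^m$ with $\tau_0=\id$ and $\tau_v(0)=v$.

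For a smooth based map $\alpha\colon T\to X$, the formula
\[
\varPhi_\alpha(z,y)=(\tau_{\chi(y)\alpha(y)}(z),y)
\]
extends by the identity to a diffeomorphism of $S^n$. Define
\[
K_\alpha=\varPhi_\alpha^{-1}(K).
\]
The map $\varPhi_\alpha$ takes $\Ga$ to the graph of $\alpha|_\Ga$. Hence $K_\alpha$ is disjoint from $\Ga$, and the inclusion $\Ga\subset M_{K_\alpha}$ induces $\alpha_*\colon F\to\pi$.

\begin{dfn}\label{dfn:conj}
Two maps $\alpha,\alpha'\colon T\to X$ are \emph{unit conjugate} if there are a finitely generated group $A$, homomorphisms $\nu\colon F\to[A,A]$ and $\phi,\phi'\colon A\to\pi$, and a simple unit $u\in\Z[\pi]$, such that
\[
\alpha_*=\phi\circ\nu,\qquad \alpha'_*=\phi'\circ\nu,\qquad \phi'(a)=u\,\phi(a)\,u^{-1}\quad\text{for all }a\in A.
\]
\end{dfn}

\section{Tubes and units of the group ring}\label{sec:tubes}
The goal of this section is to show that unit conjugate maps give homotopic families of tubes. We work in $\R^{n-3}$, with coordinates $(x,t)$.

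\subsection{Tubes}
A closed domain $W\subset\R^{n-3}$ with smooth boundary is \emph{admissible} if it agrees with some half-space $\{t\leq c\}$ outside a compact subset of $X\times\R^2$. For small $\rho>0$ consider the 3-dimensional hemisphere
\[
D_0=\{(x,t)\mid x\in\R^3\times\{0\},\ |x|^2+t^2=\rho^2,\ t\geq0\}.
\]
Let $W_0$ be a thin regular neighborhood of $\{t\leq0\}\cup D_0$ which agrees with a half-space $\{t\leq c\}$, $c>0$, over $\{|x|\geq2\rho\}$. Thus $W_0$ is a half-space with one trivial 3-handle. For $\xi\in X$ let $D_\xi$ and $W_\xi$ be the translates of $D_0$ and $W_0$ by $\xi$. We call $W_\xi$ the \emph{tube at $\xi$}. It is admissible for all $\xi$ in a given compact subset of $X$, once $\rho$ is small enough.

\subsection{Pseudoisotopies}
For a compact manifold $\Si$, let $\mathcal P(\Si)$ be the group of diffeomorphisms of $\Si\times[0,1]$ which are the identity near $\Si\times\{0\}\cup\dd\Si\times[0,1]$. We need two standard facts.

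\begin{lma}\label{lma:pseudo}\leavevmode
\begin{enumerate}
\item If $Q_0$ is the product of a compact manifold and an interval, then $\pi_0\mathcal P(Q_0)$ is abelian.
\item If $\Si$ is obtained from $Q_0$ by attaching handles of index at least $3$, then extension by the identity gives a surjection $\pi_0\mathcal P(Q_0)\to\pi_0\mathcal P(\Si)$.
\end{enumerate}
\end{lma}
\begin{proof}
For (1), compress the supports of two elements into disjoint subintervals.

For (2) we use Hudson's theorem \cite[Theorem 2.1, Addendum 2.1.2]{Hud}: for a neat compact submanifold $P\subset\Si$ of codimension at least 3, the space of concordance embeddings $P\times[0,1]\to\Si\times[0,1]$, fixed near $P\times\{0\}\cup\dd P\times[0,1]$, is connected. Let $P$ be the cocore of the last handle. By isotopy extension, any element of $\mathcal P(\Si)$ can be deformed to fix $P\times[0,1]$. It can then be deformed to fix a tubular neighborhood of $P\times[0,1]$. There is no framing obstruction, because $P\times[0,1]$ deformation retracts to $P\times\{0\}\cup\dd P\times[0,1]$. This removes the last handle from the support, and we repeat with the other handles.
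\end{proof}

\subsection{Changing the core of a tube}
\begin{prp}\label{prp:tubes}
Let $\alpha,\alpha'\colon T\to X$ be unit conjugate. For all sufficiently small $\rho$, the families $\{W_{\alpha(y)}\}_{y\in T}$ and $\{W_{\alpha'(y)}\}_{y\in T}$ are homotopic through families of admissible domains.
\end{prp}
\begin{proof}
It is enough to construct the homotopy over $\Ga$, which is a deformation retract of $T$. We may assume that $A$ in Definition~\ref{dfn:conj} is free. Indeed, a surjection from a free group onto $A$ is surjective on commutator subgroups, so $\nu$ lifts. Write $A=\pi_1(\widehat\Ga)$ for a finite wedge of circles $\widehat\Ga$, and realize $\nu,\phi,\phi'$ by based maps
\[
\nu\colon\Ga\to\widehat\Ga,\qquad\beta,\beta'\colon\widehat\Ga\to X.
\]
Homotopic maps to $X$ give homotopic families of tubes when $\rho$ is small. So we may assume that $\alpha=\beta\circ\nu$ and $\alpha'=\beta'\circ\nu$ on $\Ga$.

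Choose a compact codimension 0 submanifold $X_0\subset X$ which is a deformation retract and contains the images of $\beta$ and $\beta'$ in its interior. Put
\[
Q=X_0\times[-2,2]\subset\R^{n-4},\qquad Q_0=X_0\times[-2,-1],\qquad N=Q\times[0,1]\subset\R^{n-3},
\]
and identify $Q$ with $Q\times\{0\}$. For small $\rho$ all handles lie over the interior of $Q\setminus Q_0$. Every domain below contains $\{t\leq0\}$, and agrees with a half-space outside a compact subset of the interior of $N$. We identify such a domain with its intersection with $N$. For $\gamma\in\widehat\Ga$ write
\[
W_\gamma=W_{\beta(\gamma)},\qquad W'_\gamma=W_{\beta'(\gamma)},\qquad D'_\gamma=D_{\beta'(\gamma)}.
\]

\emph{Step 1: Moving $W'_\gamma$ into $W_\gamma$.}
We have $W_\gamma\simeq Q\vee S^3$. Up to homotopy, $N$ is obtained from $W_\gamma$ by attaching one 4-cell, namely the half-ball under $D_{\beta(\gamma)}$. Therefore $\pi_4(N,W_\gamma,\beta'(\gamma))$ is the free abelian group on the homotopy classes of paths in $Q$ from $\beta'(\gamma)$ to $\beta(\gamma)$. These groups form a local system on $\widehat\Ga$. Its stalk at the base point is $\Z[\pi]$, and its monodromy along $a\in A$ is
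\[
w\longmapsto\phi'(a)^{-1}\,w\,\phi(a).
\]
By assumption $u$ is invariant under the monodromy.

Let $\mathcal M_\gamma$ be the space of homotopies $c_s\colon D'_\gamma\to N$, $s\in[0,1]$, relative to the boundary, such that $c_0$ is the inclusion and $c_1$ has image in $W_\gamma$. These spaces form a fibration over $\widehat\Ga$. The half-ball under $D'_\gamma$ is a homotopy from the flat disk centered at $\beta'(\gamma)$ to $c_0$. Concatenating with it gives a bijection
\[
\pi_0(\mathcal M_\gamma)\cong\pi_4(N,W_\gamma,\beta'(\gamma)),
\]
compatible with monodromy. A fibration over a graph has a section through any invariant component of the fiber. So there is a section $c_{\gamma,s}$ in the component $u$.

This is a two-parameter family of maps from a 3-disk to a manifold of dimension $n-3$, and $2\cdot3+2<n-3$. By general position we may assume that each $c_{\gamma,s}$ is a neat embedding, equal to the inclusion near the boundary, and that $c_{\gamma,1}$ misses the upper boundary of $W_\gamma$. Extend these isotopies to a family of ambient isotopies $G_{\gamma,s}$ of $N$, fixed near $\dd N$.

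Now shrink $W'_\gamma$ to a very thin regular neighborhood of $Q\cup D'_\gamma$, and then apply $G_{\gamma,s}$. This is a homotopy through admissible domains from $W'_\gamma$ to a family $W''_\gamma\subset W_\gamma$ which misses the upper boundary of $W_\gamma$. The core of the handle of $W''_\gamma$ is $c_{\gamma,1}$.

\emph{Step 2: The region between $W''_\gamma$ and $W_\gamma$ is a product.}
Let $\Si''_\gamma$ and $\Si_\gamma$ be the upper boundaries of $W''_\gamma$ and $W_\gamma$. Both are diffeomorphic to $Q\,\#\,(S^3\times S^{n-7})$. The closure $V_\gamma$ of $W_\gamma\setminus W''_\gamma$ is a cobordism between them, with a vertical product structure near $\dd Q$.

Each of $W''_\gamma$ and $W_\gamma$ has a single 3-handle relative to $Q$. The inclusion induces a map
\[
H_3(W''_\gamma,Q;\Z[\pi])\longrightarrow H_3(W_\gamma,Q;\Z[\pi])
\]
of based free modules of rank one. By the choice of $c_{\gamma,1}$, it is multiplication by $u$, up to factors in $\pm\pi$. Since $u$ is a simple unit, $W''_\gamma\subset W_\gamma$ is a simple homotopy equivalence.

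The inclusions $\Si''_\gamma\subset W''_\gamma$ and $\Si_\gamma\subset W_\gamma$ are isomorphisms on $\pi_1$. By van Kampen's theorem so is $V_\gamma\subset W_\gamma$. Excision shows that the $\Z[\pi]$-chain complex of $(V_\gamma,\Si''_\gamma)$ is acyclic with zero torsion, and duality shows that the complex of $(V_\gamma,\Si_\gamma)$ is acyclic. Hence $V_\gamma$ is an $h$-cobordism of dimension at least 6 with zero torsion. By the $s$-cobordism theorem (see \cite{Mil}) it is a product, compatibly with the given structure near $\dd Q$.

\emph{Step 3: Choosing the product structures in a family.}
Let $\mathcal E_\gamma$ be the space of diffeomorphisms $\Si''_\gamma\times[0,1]\to V_\gamma$ which agree with a chosen family of collars near $\Si''_\gamma\times\{0\}$, and with the vertical structure near $\dd Q$. These spaces are nonempty by Step 2, and they form a bundle $\mathcal E\to\widehat\Ga$. The group $\mathcal P(\Si''_\gamma)$ acts transitively on $\mathcal E_\gamma$ by precomposition.

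The upper boundary of the shrunken $W'_\gamma$ is flat over $Q_0$. So $G_{\gamma,1}$ gives a family of embeddings $Q_0\to\Si''_\gamma$, and the fixed group $\mathcal P(Q_0)$ acts fiberwise on $\mathcal E$. Up to a collar, $\Si''_\gamma$ is obtained from $Q_0$ by attaching two handles, of indices $3$ and $n-7$. By Lemma~\ref{lma:pseudo}, the group $\pi_0\mathcal P(Q_0)$ is abelian and acts transitively on $\pi_0(\mathcal E_\gamma)$.

The monodromy of $A$ on $\pi_0(\mathcal E_\gamma)$ commutes with this action. A permutation which commutes with a transitive action of an abelian group is given by an element of that group. So the monodromy has abelian image, and $[A,A]$ acts trivially. It follows that $\nu^*\mathcal E$ has a section over the graph $\Ga$. Using this section, the domains
\[
W''_{\nu(y)}\cup\big(\Si''_{\nu(y)}\times[0,s]\big),\qquad y\in\Ga,\ s\in[0,1],
\]
form a homotopy through admissible domains from $W''_{\nu(y)}$ to $W_{\nu(y)}$. Together with Step 1 this proves the proposition.
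\end{proof}

\section{The conormals are Legendrian isotopic}\label{sec:leg}
In this section we prove the following theorem.

\begin{thm}[Theorem~\ref{thm:A}]\label{thm:isotopy}
If $\alpha,\alpha'\colon T\to X$ are unit conjugate, then $\La_{K_\alpha}$ and $\La_{K_{\alpha'}}$ are Legendrian isotopic in $ST^*(S^n\setminus\Ga)$.
\end{thm}

In Section~\ref{sub:pairs} we associate a Legendrian to a pair of functions. In Section~\ref{sub:spheres} we apply this to tubes, and connect the fibers $\La_{\alpha(y)}$ to the fibers $\La_{\alpha'(y)}$ in the complement of $\La_Z$. In Section~\ref{sub:moving} we convert this motion of the fibers into a motion of the conormal.

\subsection{Legendrians from pairs of functions}\label{sub:pairs}
A pair $(f,g)$ of smooth functions on $\R^m$ is \emph{regular} if $B=\{g\geq0\}$ is compact, and $0$ is a regular value both of $g$ and of $f|_{\dd B}$. For $\eps>0$ define
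\[
Y_\eps=\{(z,v)\in\R^m\times\R\mid g(z)=v^2,\ \eps f(z)=v^3\},\qquad
\theta=\eps\,df-\tfrac32v\,dg\in T^*_z\R^m .
\]

\begin{lma}\label{lma:pairs}
Let $(f,g)$ be a regular pair.
\begin{enumerate}
\item If $\theta$ has no zero on $Y_\eps$, then $Y_\eps$ is a closed manifold and $(z,v)\mapsto(z,[\theta])$ is a Legendrian embedding. We denote its image by $\La_\eps(f,g)\subset ST^*\R^m$.
\item The hypothesis of \textup{(1)} holds for all small $\eps$, uniformly in compact families of regular pairs.
\item If $f=t$ near $Z$ and $t\,\dd_tg\leq0$, then $\La_\eps(f,g)$ is disjoint from $\La_Z$.
\end{enumerate}
\end{lma}
\begin{proof}
(1) The differentials of the two defining equations are $dg-2v\,dv$ and $\eps\,df-3v^2dv$, and
\[
\theta=(\eps\,df-3v^2dv)-\tfrac32v\,(dg-2v\,dv).
\]
They are independent where $v\neq0$ because $\theta\neq0$, and where $v=0$ by regularity. So $Y_\eps$ is a closed $(m-1)$-manifold, and $\theta$ vanishes on its tangent spaces. The map is injective because $z$ determines $v$. The projection $Y_\eps\to\R^m$ is an immersion where $v\neq0$. Where $v=0$, its kernel is spanned by $\dd_v$, and $\dd_v\theta=-\frac32dg$ is independent of $\theta=\eps\,df$. So the map to $ST^*\R^m$ is an immersion everywhere.

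(2) Suppose that $\theta$ vanishes at $(z_i,v_i)\in Y_{\eps_i}$, where $\eps_i\to0$. Then $v_i\to0$, and we may assume $z_i\to z\in\dd B$. From $\eps_i\,df=\frac32v_i\,dg$ and $dg(z)\neq0$ we get $v_i=O(\eps_i)$. Hence $f(z)=\lim v_i^3/\eps_i=0$. We also get $df\wedge dg=0$ at $z$, which contradicts regularity. The same argument works with a compact space of parameters.

(3) Over $Z$ the numbers $v$ and $t$ have the same sign, so $\theta(\dd_t)=\eps-\frac32v\,\dd_tg>0$. Every covector in $\La_Z$ vanishes on $\dd_t$.
\end{proof}

In particular, a path of regular pairs gives a Legendrian isotopy when $\eps$ is small.

\begin{lma}\label{lma:fiber}
Let $(f,g)$ be a regular pair in which $g$ is a strictly concave quadratic polynomial. Suppose that $\{f\leq0\}\cap\dd B$ is a tubular neighborhood of an embedded $3$-sphere in $\dd B$. Then for small $\eps$, the Legendrian $\La_\eps(f,g)$ is isotopic to the fiber $\La_0$ in $ST^*\R^m$.
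\end{lma}
\begin{proof}
Write $z=(a,b)\in\R^4\times\R^{m-4}$. After an affine isotopy and a rescaling we may assume that $g=(4-|z|^2)/3$. Every 3-sphere in $S^{m-1}$ is unknotted, since $m-1\geq8$. So after an isotopy of $\R^m$ which preserves $g$, the sets $\{f\leq0\}$ and $\{|b|\leq|a|\}$ agree on $\dd B$. Linear interpolation from $f$ to $|b|^2-|a|^2$ is then a path of regular pairs. We may therefore assume that $f=|b|^2-|a|^2$.

For this pair, $\theta$ takes the value $v(2v^2+|z|^2)$ on the radial vector field along $Y_\eps$. So $\theta$ has no zero on $Y_\eps$ for any $\eps>0$, and we may increase $\eps$ to 1. The equations of $Y_1$ are equivalent to
\[
2|a|^2=(2+v)^2(1-v),\qquad 2|b|^2=(2-v)^2(1+v).
\]
Thus $Y_1$ is parametrized by the unit vectors $p=(p_a,p_b)\in S^{m-1}$, via
\[
v=|p_b|^2-|p_a|^2,\qquad z(p)=\big(-(2+v)p_a,\ (2-v)p_b\big).
\]
At such a point $\theta=\big((v-2)a,(v+2)b\big)=(4-v^2)p$. Hence $\La_1(f,g)=\{(z(p),[p])\}$. The embeddings $p\mapsto(c\,z(p),[p])$, $c\in[0,1]$, form a Legendrian isotopy from $\La_0$ to $\La_1(f,g)$.
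\end{proof}

\subsection{From tubes to Legendrian spheres}\label{sub:spheres}
\begin{prp}\label{prp:spheres}
Let $\alpha,\alpha'\colon T\to X$ be unit conjugate. There is a smooth family of Legendrian spheres
\[
\La^{y,s}\subset ST^*\R^m\setminus\La_Z,\qquad(y,s)\in T\times[0,1],
\]
with $\La^{y,0}=\La_{\alpha(y)}$ and $\La^{y,1}=\La_{\alpha'(y)}$.
\end{prp}
\begin{proof}
Take the homotopy of admissible domains from Proposition~\ref{prp:tubes}. We choose $\rho$ so small that the translates of $U=\{|x|<5\rho\}\subset\R^m$ by all $\alpha(y)$ and $\alpha'(y)$ are disjoint from $Z$.

Translate each domain vertically so that it agrees with $\{t\leq0\}$ at infinity. Choose a family of defining functions $h(x,t)$, so that the domain is $\{h\leq0\}$, the value $0$ is regular, and $h-t$ has compact support in $X\times\R^2$. These conditions are convex. We may therefore arrange that at the two ends of the homotopy, $h$ is the translate by $\alpha(y)$ or $\alpha'(y)$ of a fixed function $h_0$ with $\supp(h_0-t)\subset\{|x|\leq3\rho\}$.

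Let $\chi_0(r)$ be a smooth function which is $0$ for $r\leq-1$ and $1$ for $r\geq1$, and put
\[
f_h=t+\chi_0(r)(h-t).
\]
Say that $g$ is \emph{adapted} to $h$ if
\[
g=q(x)-c\,(t^2+r^2)\qquad\text{and}\qquad g>0\ \text{ on }\ \supp(h-t)\times[-1,1],
\]
where $c>0$ and $q$ is a strictly concave quadratic polynomial. The functions adapted to $h$ form a convex set.

If $g$ is adapted to $h$, then $(f_h,g)$ is regular. To see this, consider a point where $f_h=g=0$. If $(x,t)\notin\supp(h-t)$, then $df_h=dt$ and $t=0$, while $dg\neq0$ and $\dd_tg=0$. Otherwise $|r|>1$, so $\dd_rg\neq0$, while $df_h\neq0$ and $\dd_rf_h=0$. In both cases $df_h$ and $dg$ are independent. Moreover, $\La_\eps(f_h,g)$ is disjoint from $\La_Z$ by Lemma~\ref{lma:pairs}(3).

For large $R$, the function $R^2-|z|^2$ is adapted to every $h$ in our family. For small $c$, the function
\[
g_0=1-\frac{|x|^2}{(4\rho)^2}-c\,(t^2+r^2)
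\]
is adapted to $h_0$. We use $R^2-|z|^2$ along the homotopy, and at each end we interpolate linearly to the appropriate translate of $g_0$. For small $\eps$, Lemma~\ref{lma:pairs} gives a homotopy of families of Legendrians disjoint from $\La_Z$. It runs from the translates of $\La_\eps(f_{h_0},g_0)$ by $\alpha(y)$ to its translates by $\alpha'(y)$.

It remains to find one isotopy from $\La_\eps(f_{h_0},g_0)$ to $\La_0$ inside $ST^*U$, since we can then append its translates at both ends. Let $B_0=\{g_0\geq0\}$. On $\dd B_0$ we have $f_{h_0}=h_0$ where $r>0$, and $f_{h_0}=t$ where $r\leq0$. So $\{f_{h_0}\leq0\}\cap\dd B_0$ is a disk with one trivial 3-handle, that is, a tubular neighborhood of a 3-sphere. Lemma~\ref{lma:fiber} gives an isotopy to $\La_0$ in $ST^*\R^m$. We move this isotopy into $ST^*U$ by a diffeomorphism $\R^m\to U$ which is the identity near $B_0$.
\end{proof}

\subsection{Moving the conormal}\label{sub:moving}
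The motion of Proposition~\ref{prp:spheres} is defined only for $y\in T$, and we must cut it off in the $y$-direction without disturbing its endpoints. We do this by taking a commutator with a dilation.

\begin{proof}[Proof of Theorem~\ref{thm:isotopy}]
Let $a_s(y)=(1-s)\alpha(y)+s\alpha'(y)\in\R^m$. By the Legendrian isotopy extension theorem \cite[Theorem 2.6.2]{Gei}, applied with parameters, there are compactly supported contactomorphisms $\kappa_{y,s}$ of $ST^*\R^m$ with
\[
\kappa_{y,0}=\id,\qquad \tau_{a_s(y)}\,\kappa_{y,s}(\La_0)=\La^{y,s}.
\]
In particular $\kappa_{y,1}(\La_0)=\La_0$. Let $\delta_\lambda$ be the dilation $z\mapsto\lambda z$, which also preserves $\La_0$. For $y\in T$, $s\in[0,1]$ and $\lambda\in(0,1]$ define
\[
\psi_{y,s,\lambda}=\tau_{\chi(y)a_s(y)}\circ\kappa_{y,s}\circ\delta_\ell\circ\kappa_{y,s}^{-1}\circ\delta_\ell^{-1},\qquad\text{where }\ell=1-\chi(y)(1-\lambda).
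\]
This is a compactly supported contactomorphism. It is the identity when $\chi(y)=0$, so the family extends by the identity to all $y\in\R^2$. We also have
\begin{equation}\label{eq:ends}
\psi_{y,0,1}=\tau_{\chi(y)\alpha(y)},\qquad\psi_{y,1,1}=\tau_{\chi(y)\alpha'(y)}.
\end{equation}

We claim that there is $\lambda_0>0$ such that
\begin{equation}\label{eq:avoid}
\psi_{y,s,\lambda}(\La_0)\cap\La_Z=\emptyset\qquad\text{whenever $y\in\Ga$, and $s\in\{0,1\}$ or $\lambda=\lambda_0$.}
\end{equation}
For $y\in\Ga$ we have $\chi(y)=1$ and $\ell=\lambda$. If $s=0$ or $s=1$, then $\psi_{y,s,\lambda}(\La_0)$ is $\La_{\alpha(y)}$ or $\La_{\alpha'(y)}$, which misses $\La_Z$. For general $s$, suppose that all $\kappa_{y,s}$ are supported over the ball of radius $R$ about $0$. Then $\delta_\lambda\kappa_{y,s}^{-1}\delta_\lambda^{-1}(\La_0)$ lies over the ball of radius $\lambda R$. By compactness, there is a neighborhood of $\La_0$ which every $\tau_{a_s(y)}\kappa_{y,s}$ maps into the complement of $\La_Z$. This proves \eqref{eq:avoid} for small $\lambda_0$.

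Let $(s(\sigma),\lambda(\sigma))$, $\sigma\in[0,1]$, be a smooth parametrization of the polygonal path
\[
(0,1)\longrightarrow(0,\lambda_0)\longrightarrow(1,\lambda_0)\longrightarrow(1,1).
\]
Fix $\sigma$. For $w\in\La_Z$ write $\psi^{-1}_{y,s(\sigma),\lambda(\sigma)}(w)=\big(z(w,y),[\zeta(w,y)]\big)$, and consider the map
\[
\La_Z\times\R^2\longrightarrow ST^*(\R^m\times\R^2),\qquad
(w,y)\longmapsto\Big((z,y),\ \Big[\zeta\cdot dz-\sum_{i=1}^2\big(\zeta\cdot\dd_{y_i}z\big)\,dy_i\Big]\Big).
\]
It is Legendrian, because for each fixed $y$ the map $w\mapsto(z,[\zeta])$ is Legendrian. It is an embedding, because $y$ and $(z,[\zeta])$ can be read off smoothly from the image. Outside a compact subset of the chart its image agrees with $\La_K$. So it extends to a closed Legendrian $\La^\sigma\subset ST^*S^n$, which depends smoothly on $\sigma$.

By \eqref{eq:avoid}, $\La^\sigma$ has no point over $\{0\}\times\Ga$. By \eqref{eq:ends}, the part of $\La^0$ over the chart is the unit conormal of $\bigcup_y\tau_{\chi(y)\alpha(y)}^{-1}(Z)\times\{y\}$. Hence $\La^0=\La_{K_\alpha}$, and in the same way $\La^1=\La_{K_{\alpha'}}$.
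\end{proof}

\section{Applications}\label{sec:app}
The first goal of this section is Theorem~\ref{thm:B}. In Section~\ref{sub:algebra} we construct a knot group with infinitely many finite subgroups which are conjugate by simple units, but inequivalent under automorphisms. In Section~\ref{sub:satellites} we form satellite knots whose groups remember these subgroups. The second goal is Theorem~\ref{thm:C}, which is proved in Section~\ref{sub:proj}.

We use the following two theorems.

\begin{thm}[Hertweck {\cite[Theorem A]{Her}}]\label{thm:hertweck}
There are a finite group $G$, a non-inner automorphism $\eta$ of $G$, and a unit $w\in\Z[G]$, such that $\eta(g)=wgw^{-1}$ for all $g\in G$.
\end{thm}

\begin{thm}[Kervaire \cite{Ker}]\label{thm:kervaire}
Let $L$ be a finitely presented group which is normally generated by $d$ elements and has $H_1(L)\cong\Z^d$ and $H_2(L)=0$. For every $q\geq5$, $L$ is the group of a smooth link of $d$ copies of $S^{q-2}$ in $S^q$.
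\end{thm}

We also use standard properties of the universal central extension $\widetilde P\to P$ of a perfect group. It has $H_1(\widetilde P)=H_2(\widetilde P)=0$, and it is finitely presented if $P$ is. No proper subgroup of $\widetilde P$ surjects onto $P$. A homomorphism to $P$ from a group with $H_1=H_2=0$ lifts uniquely to $\widetilde P$.

\subsection{Finite subgroups which are conjugate by simple units}\label{sub:algebra}
Let $G,\eta,w$ be as in Theorem~\ref{thm:hertweck}. Put
\[
A=(G\times G)\rtimes\Z/2,\qquad C=[A,A],
\]
where $\Z/2$ exchanges the factors. Note that $C$ contains $(g,g^{-1})$ for every $g\in G$.

\begin{lma}\label{lma:finite}
There is a finite set $\Om$ with $|\Om|\geq8$ such that the universal central extension $E$ of $\Alt(\Om)$ admits homomorphisms $\beta_0,\beta_1\colon A\to E$ with the following properties.
\begin{enumerate}
\item There is a unit $b\in\Z[E]$ with $\beta_1=b\,\beta_0\,b^{-1}$.
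\item The action of $A$ on $\Om$ through $\beta_0$ is faithful, and $\beta_0(C)$ has no fixed point in $\Om$.
\item The number $c$ of fixed points of $\beta_1(C)$ in $\Om$ is positive.
\end{enumerate}
\end{lma}
\begin{proof}
The unit $\hat w=w\otimes w\in\Z[G\times G]$ commutes with the exchange of factors. So conjugation by $\hat w$ is an automorphism $\hat\eta$ of $A$, equal to $\eta\times\eta$ on $G\times G$.

Let $A\times A$ act on $\Om_0=A\sqcup(A\times A)$, by $(a,a')\cdot\omega=a\omega a'^{-1}$ on the first part and by left multiplication on the second. Let $\Om$ consist of four copies of $\Om_0$, so that $A\times A\subset\Alt(\Om)$. By Schur's theorem, $E$ is the preimage of $\Alt(\Om)$ in $\mathrm{Spin}(|\Om|)$. The diagonal map $O(l)\to SO(4l)$ factors through the simply connected group $\mathrm{Sp}(l)$, so it lifts to $\mathrm{Spin}(4l)$. Hence $A\times A$ lifts to a subgroup of $E$. Define
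\[
\beta_0(a)=(\hat\eta(a),a),\qquad\beta_1(a)=(a,a),\qquad b=\hat w^{-1}\otimes1.
\]
Then (1) holds, $\beta_0$ is faithful, and $\beta_1(C)$ fixes $1\in A\subset\Om_0$.

A fixed point of $\beta_0(C)$ would be an element $\omega\in A$ with $\hat\eta(a)=\omega a\omega^{-1}$ for all $a\in C$. Take $a=(g,g^{-1})$ and compare first coordinates. If $\omega\in G\times G$, we find that $\eta$ is inner. Otherwise $\eta$ is inversion followed by an inner automorphism. Then inversion is an automorphism, so $G$ is abelian, $\Z[G]$ is commutative and $\eta=\id$. Both cases are impossible.
\end{proof}

\begin{prp}\label{prp:algebra}
There is a one-ended group $\pi$, which is the group of a knot in $S^{n-5}$, and there are injective homomorphisms $\phi_j\colon A\to\pi$ for $j\geq0$, such that
\begin{enumerate}
\item each $\phi_j$ is conjugate to $\phi_0$ by a simple unit of $\Z[\pi]$, and
\item if $i\neq j$, then no automorphism of $\pi$ takes $\phi_i(C)$ to $\phi_j(C)$.
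\end{enumerate}
\end{prp}
\begin{proof}
\emph{The group.} Let $H$ be Houghton's group of those permutations of $\Om\times\N$ which are eventually a translation on each ray $\{\omega\}\times\N$. It is finitely presented because there are at least three rays \cite{Bro}. It is generated by the finitary permutations together with the shifts $s_{\omega\omega'}$. Here $s_{\omega\omega'}$ translates the line formed by two distinct rays one step, from $\omega$ towards $\omega'$. Let
\[
\varPi=H\rtimes\Alt(\Om)\subset\mathrm{Sym}(\Om\times\N),
\]
where $\Alt(\Om)$ permutes the rays.

We claim that $\Alt(\Om)$ normally generates $\varPi$. In the quotient by its normal closure, all shifts have the same image $s$. Label three of the rays by $1,2,3$. The commutator $[s_{12},s_{13}]$ is a transposition, so every finitary permutation has trivial image. Since $s_{12}s_{21}$ and $s_{12}s_{23}s_{31}$ are finitary, we get $s^2=s^3=1$. This proves the claim, and in particular $\varPi$ is perfect. Define
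\[
\pi=\Z\times\widetilde\varPi.
\]
This group is finitely presented, with $H_1(\pi)\cong\Z$ and $H_2(\pi)=0$. It is one-ended, being a product of two infinite finitely generated groups.

Let $\mu\in\pi$ be an element whose first coordinate generates $\Z$, and whose second coordinate lifts a nontrivial element of $\Alt(\Om)$. Some commutator of $\mu$ with an element of $\widetilde\varPi$ lifts a nontrivial element of the simple group $\Alt(\Om)$. By the claim, the normal closure of this commutator surjects onto $\varPi$, so it equals $\widetilde\varPi$. Hence $\mu$ normally generates $\pi$, and $\pi$ is a knot group by Theorem~\ref{thm:kervaire}.

\emph{The homomorphisms.} Let $E_\infty$ be the group of eventually constant sequences $(e_0,e_1,\ldots)$ in $E$. It acts on $\Om\times\N$ by $(\omega,i)\mapsto(e_i\omega,i)$, which gives a homomorphism $E_\infty\to\varPi$. Since $E_\infty$ is an increasing union of finite powers of $E$, it has $H_1=H_2=0$. So the homomorphism lifts to $E_\infty\to\widetilde\varPi\subset\pi$. Let $\phi_j(a)\in\pi$ be the image of
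\[
\big(1,\underbrace{\beta_1(a),\ldots,\beta_1(a)}_{j},\beta_0(a),\beta_0(a),\ldots\big).
\]
By Lemma~\ref{lma:finite}(2), $\phi_j$ is injective.

Let $\iota_i\colon E\to\pi$ be the restriction of the lift to the $i$-th coordinate. Then $\phi_j=u_j\phi_0u_j^{-1}$, where
\[
u_j=\iota_0(b)^{-j}\,\iota_1(b)\cdots\iota_j(b).
\]
The projections of the $\iota_i$ to $\varPi$ are conjugate by finitary permutations. By uniqueness of lifts, the $\iota_i$ are conjugate in $\pi$. So the units $\iota_i(b)$ all have the same class in $\Wh(\pi)$, and $u_j$ is simple. This proves (1).

The center of $\varPi$ is trivial, so $\varPi$ is the quotient of $\pi$ by its center. Thus an automorphism of $\pi$ induces one of $\varPi$. If a permutation group of an infinite set contains all finitary even permutations, then each of its automorphisms is conjugation by a permutation \cite[Theorem 8.2A]{DM}. Hence automorphisms of $\pi$ preserve the number of fixed points of a subgroup in $\Om\times\N$. For $\phi_j(C)$ this number is $|\Om|+jc$, which proves (2).
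\end{proof}

\subsection{Satellite knots with different groups}\label{sub:satellites}
Recall that $F=\pi_1(\Ga)$ is free of rank $d$. The next lemma is a version of the usual satellite construction.

\begin{lma}\label{lma:satellite}
Let $L$ be a finitely presented group with $H_2(L)=0$. Let $\iota\colon F\to L$ be a homomorphism which is an isomorphism on $H_1$ and whose image normally generates $L$. Then there is an open embedding $e\colon S^n\setminus\Ga\to\R^n$ such that, for every $\alpha\colon T\to X$, the group of the knot $e(K_\alpha)$ is the pushout of
\[
\pi\xleftarrow{\ \alpha_*\ }F\xrightarrow{\ \iota\ }L.
\]
\end{lma}
\begin{proof}
By Theorem~\ref{thm:kervaire}, $L$ is the group of a $d$-component link in $S^n$. Surgery on this link gives a closed orientable manifold $M$ with $\pi_1(M)=L$ and $H_i(M)=0$ for $2\leq i\leq n-2$. Embed $\Ga$ in $M$ so that it induces $\iota$. The regular neighborhoods of $\Ga$ in $M$ and in $S^n$ are orientable 1-handlebodies, so we may identify them by a diffeomorphism which induces the identity of $F$. Let $M^\circ$ and $S^\circ$ be the complements of their interiors, and glue them along their common boundary to form
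\[
M'=M^\circ\cup S^\circ.
\]

By general position, $\pi_1(M^\circ)=L$ and $\pi_1(S^\circ)=1$, and the common boundary has fundamental group $F$. Since $\iota(F)$ normally generates $L$, the manifold $M'$ is simply connected. For $2\leq i\leq n-3$ we have $H_i(M^\circ)=0$ and $H_i(M',M^\circ)\cong H_i(S^n,\Ga)$. The latter group vanishes unless $i=2$, in which case it maps isomorphically onto $H_1(M^\circ)$. So $H_i(M')=0$ for $1\leq i\leq n-3$, and $M'$ is a homotopy sphere by Poincar\'e duality. After taking a connected sum with its inverse inside $M^\circ$, we may assume that $M'$ is diffeomorphic to $S^n$.

Identify $S^n\setminus\Ga$ with the interior of $S^\circ$ by pushing away from $\Ga$, and remove a point from the interior of $M^\circ$. This defines $e$. The group of $e(K_\alpha)$ is then given by van Kampen's theorem.
\end{proof}

\begin{thm}[Theorem~\ref{thm:B}]\label{thm:groups}
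For every $n\geq12$ there are knots $K_j\subset\R^n$, $j\geq0$, with Legendrian isotopic unit conormals and pairwise non-isomorphic groups.
\end{thm}
\begin{proof}
\emph{The knots.} Take $\pi$ and $\phi_j$ from Proposition~\ref{prp:algebra}, and let $K\subset S^n$ be a spun knot with group $\pi$. Choose $d$ and a surjection $\nu\colon F\to C$, and let $\alpha_j\colon T\to X$ induce $\phi_j\circ\nu$. Define
\[
L=F\times E,\qquad\iota(\gamma)=\big(\gamma,\beta_0(\nu(\gamma))\big).
\]
Then $H_2(L)=0$ and $\iota$ is an isomorphism on $H_1$. The normal closure of $\iota(F)$ contains $[\beta_0(C),E]$, which has nontrivial image in the simple group $\Alt(\Om)$. So it contains $E$, and hence equals $L$. Let $e$ be the embedding from Lemma~\ref{lma:satellite}, and put
\[
K_j=e(K_{\alpha_j})\subset\R^n.
\]

\emph{The conormals are isotopic.} The maps $\alpha_0$ and $\alpha_j$ are unit conjugate. By Theorem~\ref{thm:isotopy}, the conormals of $K_{\alpha_0}$ and $K_{\alpha_j}$ are Legendrian isotopic in $ST^*(S^n\setminus\Ga)$. The contact lift of $e$ carries this to a Legendrian isotopy from $\La_{K_0}$ to $\La_{K_j}$.

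\emph{The groups are different.} The kernel of $\phi_j\circ\nu$ is $\ker\nu$, and $\iota(\ker\nu)=\ker\nu\times\{1\}$. So the group of $K_j$ is the amalgamated product
\[
G_j=\pi*_C(C\times E),
\]
where $C$ is embedded in $\pi$ by $\phi_j$, and in $C\times E$ as the graph of $\beta_0$. In the Bass--Serre tree of $G_j$ the edge stabilizers are finite, and the infinite vertex stabilizers are the conjugates of $\pi$.

Let $\varphi\colon G_i\to G_j$ be an isomorphism. A finitely generated one-ended group fixes a vertex whenever it acts on a tree without inversions and with finite edge stabilizers (see \cite{SW}). So after composing $\varphi$ with a conjugation we have $\varphi(\pi)\subset\pi$. Similarly $\varphi^{-1}(\pi)\subset g\pi g^{-1}$ for some $g\in G_i$. Then $\pi\subset g\pi g^{-1}$. An infinite group cannot fix two distinct vertices, so $g\in\pi$, and therefore $\varphi(\pi)=\pi$.

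Let $\zeta$ be the nontrivial central element of $E$. In $G_i$ it commutes with $\phi_i(C)$ and does not belong to $\pi$. Thus $\varphi(\phi_i(C))$ fixes two distinct vertices of the tree of $G_j$, namely the vertex with stabilizer $\pi$ and its translate by $\varphi(\zeta)$. It therefore fixes an edge at the first vertex, and so lies in a $\pi$-conjugate of $\phi_j(C)$. The two groups have the same order, so this inclusion is an equality. Hence an automorphism of $\pi$ takes $\phi_i(C)$ to $\phi_j(C)$, and $i=j$ by Proposition~\ref{prp:algebra}(2).
\end{proof}

\subsection{The projectivized conormal determines the group}\label{sub:proj}
The first half of the next proof is Shende's recovery of the group ring \cite[Section 2]{She}. We then show that an antipodally symmetric isotopy preserves the involution $\overline{\sum n_gg}=\sum n_gg^{-1}$. It is a classical observation that an integral group ring together with this involution determines the group.

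\begin{thm}[Theorem~\ref{thm:C}]\label{thm:proj}
Let $K,K'\subset\R^n$ be closed submanifolds of codimension at least $2$. If $P\La_K$ and $P\La_{K'}$ are Legendrian isotopic in $PT^*\R^n$, then $\pi_1(M_K)\cong\pi_1(M_{K'})$.
\end{thm}
\begin{proof}
Extend the isotopy to a compactly supported contact isotopy of $PT^*\R^n$, parametrized by $s\in\R$ and stationary for $s\leq0$ and $s\geq1$. It lifts to a homogeneous Hamiltonian isotopy $\psi_s$ of $T^*\R^n\setminus0$ which commutes with multiplication by $-1$. Its Hamiltonian $h_s$ is therefore odd. Let $\widehat\La_K\subset T^*\R^n\setminus 0$ be the cone over $\La_K$. Then
\[
\mathcal L=\big\{\big(\psi_s(p),\,s,\,-h_s(\psi_s(p))\big)\bigm|p\in\widehat\La_K,\ s\in\R\big\}\subset T^*\R^n\times T^*\R
\]
is invariant under multiplication by $-1$ in the fibers.

Let $\mathcal D$ be the derived category of locally bounded complexes of sheaves of abelian groups on $\R^n\times\R$ with microsupport in the union of $\mathcal L$ and the zero section. Define the categories $\mathcal D_K$ and $\mathcal D_{K'}$ on $\R^n$ in the same way, using $\widehat\La_K$ and $\widehat\La_{K'}$. By \cite[Proposition 3.12]{GKS}, restriction to a slice $s<0$ is an equivalence $\mathcal D\to\mathcal D_K$, and restriction to a slice $s>1$ is an equivalence $\mathcal D\to\mathcal D_{K'}$.

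Choose $x\in\R^n$ far from $K$, $K'$ and the support of the isotopy, and write $\pi=\pi_1(M_K,x)$ and $\pi'=\pi_1(M_{K'},x)$. Every $\mathcal F\in\mathcal D$ is locally constant near $\{x\}\times\R$, on $M_K\times\{s<0\}$, and on $M_{K'}\times\{s>1\}$. So the group
\[
\mathcal H(\mathcal F)=H^0(\mathcal F_{(x,s)})
\]
is independent of $s$, and it carries natural actions of both $\pi$ and $\pi'$.

We claim that the map $\Z[\pi]\to\End(\mathcal H)$ to the ring of natural endomorphisms is an isomorphism. Regard $\mathcal H$ as a functor on $\mathcal D_K$, and let $j\colon M_K\to\R^n$ be the inclusion. Both arrows in
\[
\mathcal F\longleftarrow j_!\,\tau_{\leq0}\,j^{-1}\mathcal F\longrightarrow j_!\,H^0(j^{-1}\mathcal F)
\]
lie in $\mathcal D_K$ and become isomorphisms under $\mathcal H$. So an endomorphism of $\mathcal H$ is determined by its values on extensions by zero of local systems on $M_K$. On these objects, $\mathcal H$ is the forgetful functor from $\Z[\pi]$-modules to abelian groups, whose endomorphism ring is $\Z[\pi]$. This proves the claim. The same holds for $\pi'$. We obtain a ring isomorphism
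\[
\varphi\colon\Z[\pi']\to\Z[\pi]
\]
such that $g\in\pi'$ and $\varphi(g)$ act in the same way on $\mathcal H(\mathcal F)$ for every $\mathcal F\in\mathcal D$.

Now let $\mathcal F\in\mathcal D$ correspond to the extension by zero of the local system on $M_K$ with stalk $V=\Z[\pi]$. The microsupport of $\mathcal F^\vee=R\mathcal{H}om(\mathcal F,\Z)$ is contained in the negative of the microsupport of $\mathcal F$ \cite[Proposition 5.4.14]{KS}. Since $\mathcal L=-\mathcal L$, we have $\mathcal F^\vee\in\mathcal D$. Moreover $\mathcal H(\mathcal F^\vee)=\Hom(V,\Z)$, and both $\pi$ and $\pi'$ act on it by the duals of their actions on $V$. For $g\in\pi'$, $\xi\in\Hom(V,\Z)$ and $v\in V$ we get
\[
\xi\big(\varphi(g)^{-1}v\big)=\xi(g^{-1}v)=(g\xi)(v)=(\varphi(g)\xi)(v)=\xi\big(\overline{\varphi(g)}\,v\big).
\]
Hence $\overline{\varphi(g)}\,\varphi(g)=1$. The coefficient of the identity element on the left is the sum of the squares of the coefficients of $\varphi(g)$. It follows that $\varphi(g)\in\pm\pi$. By symmetry, $\varphi$ restricts to an isomorphism $\pm\pi'\to\pm\pi$, and dividing by $\pm1$ gives $\pi'\cong\pi$.
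\end{proof}

\end{document}
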